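# Lifting supercuspidal representations mod $\ell$

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

This paper shows that every supercuspidal $\overline{\mathbf F}_\ell$-representation of a tame $p$-adic reductive group, with $p$ not dividing the order of the Weyl group, is the reduction of an $\ell$-adic one. The only condition on $\ell$ is $\ell\neq p$.

Let $K$ be a non-archimedean local field with residue field $\mathbf F_q$ of characteristic $p$, and let $G$ be the group of $K$-points of a connected reductive group. An irreducible smooth representation is *cuspidal* if its proper Jacquet modules vanish. It is *supercuspidal* if it is not a subquotient of a representation induced from a proper parabolic subgroup. We use the same terms for finite reductive groups, and write $r_\ell$ for semisimplified reduction mod $\ell$.

The main result is the following.

**Theorem 1** *Let $\ell\ne p$, and let $\bar\pi$ be an irreducible supercuspidal $\overline{\mathbf F}_\ell$-representation of $G$. Assume one of the following:*

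*(a) $G$ splits over a tamely ramified extension, and $p$ does not divide the order of its absolute Weyl group;*

*(b) $G$ is a unitary, symplectic or special orthogonal group, and $p$ is odd;*

*(c) $\bar\pi$ has depth zero, and $p>5$.*

*Then there is an irreducible supercuspidal $\overline{\mathbf Q}_\ell$-representation $\pi$ of $G$, integral and with central character of finite order, such that $r_\ell(\pi)\cong\bar\pi$.*

We deduce this from a theorem on finite groups. Call the types ${}^3D_4$, $G_2$, $F_4$, $E_6$, ${}^2E_6$, $E_7$, $E_8$ *exceptional*, and all others *classical*. For a connected reductive group $\mathbf H$ over $\mathbf F_q$ consider the condition
$$p\text{ is good for every exceptional simple factor of }\mathbf H.\qquad(*)$$

**Theorem 2** *Let $\ell\neq p$, let $\mathbf H$ satisfy $(*)$, and put $H=\mathbf H(\mathbf F_q)$. Let $E$ be a finite group containing $H$ as a normal subgroup with solvable quotient. Suppose that $E$ acts on $\mathbf H$ by $\mathbf F_q$-automorphisms, extending the inner action of $H$ and inducing conjugation on $H$. Then every irreducible $\overline{\mathbf F}_\ell$-representation of $E$ whose restriction to $H$ has supercuspidal constituents lifts to $\overline{\mathbf Q}_\ell$.*

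**Remarks.**

1. For $GL_n(K)$, the mod $\ell$ Langlands parameter of $\bar\pi$ is obtained by lifting $\bar\pi$ and reducing the parameter of the lift [V2]. One needs to know that a lift exists [V1], and that the answer does not depend on it, which is the theorem of Khare [Kh] and Vignéras. The second fact now holds for all $G$, because the parameters of Fargues and Scholze [FS] are compatible with reduction. Theorem 1 supplies the first. So in cases (a) and (b), the supercuspidal representations mod $\ell$ are exactly the congruence classes of integral $\ell$-adic representations with irreducible supercuspidal reduction, and their parameters are obtained as for $GL_n$.

2. Lifting was also known for inner forms of $GL_n$, by work of Dat and of Mínguez and Sécherre. The theorem becomes false if "supercuspidal" is weakened to "cuspidal", already for $GL_2$ of a quaternion algebra. See the survey [V3] for both statements.

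3. Hiss [Hi] related lifting for finite groups to Geck's conjecture on the reduction of cuspidal characters; see also the discussion of [Co, Question 2.10.4]. The closest earlier result is that of Dudas and Malle [DM]. They obtain Theorem 2 for $E=H$ and unipotent representations, when $p$ and $\ell$ are good and $\ell$ is prime to the number of rational components of the centre. Theorem 1 needs all Lusztig series, all primes $\ell$, disconnected centres, and groups $E$ larger than $H$. For such $E$ the irreducibility of a reduction on $H$ is not enough, since a cocycle of $\ell$-power order could obstruct the lift.

4. I do not treat every group in every residue characteristic. The hypotheses (a)–(c) ensure $(*)$ and allow the use of the published lists of cuspidal types. In (c) the proof works for any $p$ for which the reductive quotient satisfies $(*)$.

### 1.1 Sketch of proof

The theory of types reduces Theorem 1 to Theorem 2. If $H$ is a torus, then $E$ is solvable and Theorem 2 is the theorem of Fong and Swan. The aim is to reduce to that theorem by removing the semisimple part of $H$. For this we lift the representation on each simple factor together with its intertwining operators, in such a way that only roots of unity of order prime to $\ell$ occur in the resulting cocycle (Proposition 2).

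The lift is found among the cuspidal characters in the Lusztig series of $\ell$-regular elements, so we need their reductions to be irreducible (Proposition 1). To a Brauer character we attach its Deligne–Lusztig multiplicities, a function on a coset of a Weyl group. The projective modules that Eteve and Zhu construct from tilting sheaves give inequalities for this function. In the limit these show that certain vanishing conditions pass from a character to its modular constituents (Lemma 1). In classical types the conditions determine the function up to a scalar (Lemma 2), and the scalar is forced to be $1$. In exceptional types one case remains, in $E_8$, and we settle it with generalised Gelfand–Graev characters.

## 2 The proof

Put $k=\overline{\mathbf F}_\ell$. We write $F$ for the Frobenius of a group over $\mathbf F_q$, and $\chi^\circ$ for the Brauer character of the reduction of a character $\chi$.

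An irreducible $kH$-module $\tau$ is supercuspidal if and only if it is not a subquotient of $k[H/U]$, for $U$ the unipotent radical of any proper parabolic subgroup. Equivalently, its projective cover has no $U$-invariants, that is, every irreducible character whose reduction contains $\tau$ is cuspidal (cf. [Hi]). Suppose that $\mathbf H'\to\mathbf H$ induces an isomorphism of adjoint groups. The first description shows that $\tau$ is supercuspidal if and only if the constituents of its restriction to $H'$ are.

Until the end of Lemma 3, the group $\mathbf H$ has connected centre and irreducible root system, and satisfies $(*)$. Let $W$ be its Weyl group. Fix a semisimple element $s$ of the dual group $H^*$, of order prime to $\ell$. Its centraliser $\mathbf C$ is connected, with Weyl group $W_s\subset W$. The pairs $(T_x,\theta_x)$ consisting of a torus and a character attached to $s$ are indexed by a coset $X=W_sw_1$, where $w_1$ has minimal length. By [BM], the series $\mathcal E(H,st)$, with $t$ an $\ell$-element of $\mathbf C^F$, together form a union of blocks $B_s$.

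For $x\in X$ and a Brauer character $\varphi$ in $B_s$, put
$$\Psi_x=(-1)^{l(x)}\sum_{\eta}R_{T_x}(\theta_x\eta),\qquad e_\varphi(x)=\langle\Psi_x,\varphi\rangle ,$$
where $\eta$ runs over the characters of $T_x$ of $\ell$-power order. As $\Psi_x$ is a virtual projective character, $e_\varphi$ is an integer-valued twisted class function on $X$. We extend it linearly, and write $e_\chi$ for $e_{\chi^\circ}$. We use three standard facts.

(A) If $\chi\in\mathcal E(H,s)$, then $e_\chi(x)=(-1)^{l(x)}\langle R_{T_x}(\theta_x),\chi\rangle$. By Jordan decomposition [L1], this is the corresponding function for a unipotent character of $\mathbf C^F$, which is cuspidal if $\chi$ is. In particular $e_\chi$ is a product over the $F$-orbits of simple factors of $\mathbf C$. We regard such an orbit as one simple group over an extension of $\mathbf F_q$.

(B) If $\varphi$ is cuspidal, then $e_\varphi$ is *elliptic*: it vanishes unless the torus dual to $T_x$ is anisotropic modulo the centre of $\mathbf C$. Indeed, the other $\Psi_x$ are Harish-Chandra induced from virtual projective characters of proper Levi subgroups.

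(C) If $\Xi$ is a linear combination of Green functions, its component in $B_s$ is a combination of the $\Psi_x$. So $\langle\Xi,\varphi\rangle$ is a linear function of $e_\varphi$. Taking the regular character for $\Xi$, we see that $\varphi(1)$ is such a function.

Let $J$ be a set of simple reflections of $W_s$. We say that $J$ *kills* a function $f$ on $X$ if $\sum_{v\in W_J}f(vx)=0$ for all $x\in X$. For a class function, this means that no irreducible constituent of $f$ has non-zero $W_J$-invariants.

**Lemma 1** *Let $\chi\in\mathcal E(H,s)$, and let $\varphi$ be a constituent of $\chi^\circ$. If $J$ kills $e_\chi$, then $J$ kills $e_\varphi$.*

**Proof.** We use the free-monodromic Hecke category of $\mathbf H$ over $\overline{\mathbf Z}_\ell$. It has a standard object $\Delta_{w,\vartheta}$ for each $w\in W$ and each element $\vartheta$ of the dual torus of order prime to $\ell$. The following results are taken from [E1], [E2]; see also [Z, §4].

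(i) Tilting objects are stable under convolution. In the Grothendieck group, standard objects with matching parameters multiply as the elements of $W$ do.

(ii) Let $r$ be a simple reflection of $W$. If $r\notin W_\vartheta$, then $\Delta_{r,\vartheta}$ is tilting. If $r\in W_\vartheta$, there is a tilting object of class $[\Delta_{1,\vartheta}]+[\Delta_{r,\vartheta}]$.

(iii) The horocycle transform to the derived category of $\overline{\mathbf Z}_\ell H$-modules takes tilting objects to finitely generated projective modules. For $x\in X$, it takes $\Delta_{x,s}$ to the $\theta_x$-block of $R\Gamma_c(Y_x)[l(x)]$, where $Y_x$ is the Deligne–Lusztig variety with its $T_x$-action. This complex has character $\Psi_x$.

Call an element of $W$ *clean* if it is a product of simple reflections, each lying outside the stabiliser of the parameter on which it acts. The element $w_1$ is clean.

Each simple reflection of $W_s$ is conjugate by a clean element to a simple reflection of $W$. To see this, let $\alpha$ be its root. If $\alpha$ is not simple for $W$, choose a simple root $\beta$ with $(\alpha,\beta)>0$. Then $\beta$ is not a root of $\mathbf C$, since distinct simple roots of $\mathbf C$ have non-positive product. The reflection in $\beta$ lowers the height of $\alpha$ and keeps it simple for the new parameter, so we may continue by induction.

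By (i) and (ii), for any simple reflections $r_1,\dots,r_m$ of $W_s$ there is therefore a tilting object of class
$$b=(1+r_1)\cdots(1+r_m)w_1 .$$
Pair the projective character given by (iii) with $\varphi$ and with $\chi^\circ-\varphi$. This gives
$$0\le e_\varphi(b)\le e_\chi(b).$$

Put $u=\prod_{r\in J}(1+r)/2$, in any order. This is a product of orthogonal projections in $\mathbf R[W_s]$, so its powers converge to the projection $|W_J|^{-1}\sum_{v\in W_J}v$ onto the intersection of their images. The inequality holds for $u^Nb$. Letting $N\to\infty$ gives $\sum_{v\in W_J}e_\varphi(vb)=0$. The elements $b$ span $\mathbf Q[X]$, and the lemma follows. $\square$

The simple groups of classical type with a cuspidal unipotent character are listed below. Each has exactly one such character [L1]. In the last column we choose parabolic subgroups $W_J$ of the Weyl group. Here $W_m$ is the hyperoctahedral group of rank $m$.

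| type | $n$ | subgroups $W_J$ |
|---|---|---|
| ${}^2A_{n-1}$ | $d(d+1)/2,\ d\ge2$ | $S_{d+1}$ |
| $B_n$, $C_n$ | $d(d+1),\ d\ge 1$ | $W_{d+1}$, and $S_{2d+1}$ if $d>1$ |
| $D_n$ ($d$ even), ${}^2D_n$ ($d$ odd) | $d^2,\ d\ge2$ | $S_{2d}$ |

**Lemma 2** *In each of these types, let $f_0$ be the function $e_\lambda$ of the cuspidal unipotent character $\lambda$. Then $f_0$ spans the space of elliptic class functions killed by the chosen sets $J$. It takes the value $\pm1$ somewhere, and it is non-zero at the torus on which $F$ acts by $-q$.*

**Proof.** The sign $(-1)^{l(x)}$ is constant on elliptic classes, so we may ignore it. We use the usual notation for symmetric functions.

In type ${}^2A_{n-1}$, multiplication by the longest element identifies twisted classes with classes of $S_n$. The elliptic classes are those with all cycles odd. We have $f_0=\pm\chi^\delta$ for $\delta=(d,d-1,\dots,1)$, and a function is killed by $J$ if and only if all its constituents $\chi^\nu$ have $\nu_1\le d$.

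The elliptic functions have as a basis Schur's functions $P_\mu$, with $\mu$ strict, and $P_\mu$ is $s_\mu$ plus terms lower in the dominance order. The lexicographically largest $\mu$ occurring in an elliptic function killed by $J$ thus has $\mu_1\le d$. This forces $\mu=\delta$, the smallest strict partition of $n$, so the space is a line. The value of $\chi^\delta$ at the partition formed by the diagonal hook lengths of $\delta$ is $\pm1$, and its value at the identity is non-zero.

In the other types, regard an elliptic function $f$ as a class function on $W_n$ supported on elements with only negative cycles. In type $D$ we extend it by zero from the relevant coset of $W(D_n)$; these classes do not split. There is a symmetric function $g=\sum c_\nu s_\nu$ such that the value of $f$ at negative cycle type $\mu$ is
$$2^{l(\mu)}\langle g,p_\mu\rangle ,$$
where $l(\mu)$ is the number of parts. Then $c_\nu$ is the coefficient in $f$ of the character labelled by the bipartition $(\nu,\emptyset)$.

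Put $m_0=2d+1$ in types $B$ and $C$, and $m_0=2d$ in type $D$. Suppose that $f$ is killed by the chosen sets. For $a+b=m$ with $m_0\le m\le n$, the character $((a),(b))$ of $W_m$ has $S_m$-invariants. It therefore does not occur in the restriction of $f$ to $W_m\times W_{n-m}$. Its value at negative cycle type $\mu$ is $(-1)^b\langle h_ae_b,p_\mu\rangle$, so $(h_ae_b)^\perp g=0$. The products $h_ae_b$ span the Schur functions of hook shape. Hence $s_\gamma^\perp g=0$ for every hook $\gamma$ of size at least $m_0$.

Choose $\nu$ with $c_\nu\neq0$ for which the hook $\gamma$ formed by the first row and column is as large as possible. Every partition that occurs in $g$ and contains $\gamma$ has the same first row and column as $\nu$. Removing $\gamma$ from these partitions leaves distinct straight shapes, so $s_\gamma^\perp g\ne0$. It follows that every $\nu$ occurring in $g$ has $\nu_1+l(\nu)\le m_0$.

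Since $n=\lfloor m_0^2/4\rfloor$, such a $\nu$ is a rectangle. It is $(d^d)$ in type $D$, and $(d^{d+1})$ or $((d+1)^d)$ in types $B$ and $C$. In the latter types the subgroup $W_{d+1}$ gives $h_{d+1}^\perp g=0$, which excludes the second rectangle. So the space has dimension at most one.

By Lusztig's formula [L1, 4.23], the constituents $(\alpha,\beta)$ of $f_0$ are those whose symbol has the entries $0,1,\dots,m_0-1$, and each has coefficient $\pm2^{-d}$. They satisfy $\alpha_1+\beta_1<m_0$, and in types $B$ and $C$ also $\alpha_1\le d$. Thus $f_0$ is killed by the chosen sets, and corresponds to $g=\pm2^{-d}s_\nu$ for the rectangle $\nu$. This rectangle has $d$ diagonal hooks, so $f_0=\pm1$ at the partition formed by their lengths. Finally $f_0\ne0$ at $\mu=(1^n)$. $\square$

**Proposition 1** *Let $\chi\in\mathcal E(H,s)$ be cuspidal. Then $\chi^\circ$ is irreducible. If $\mathbf H$ is not of type $G_2$, $F_4$ or $E_8$, then $e_\chi$ takes the value $\pm1$.*

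**Proof.** Let $\varphi$ be an irreducible constituent of $\chi^\circ$. It is cuspidal.

Suppose first that all simple factors of $\mathbf C$ are classical. Apply (A), (B) and Lemmas 1 and 2 to each factor. We get $e_\varphi=c\,e_\chi$ for a scalar $c$, and $c$ is an integer because $e_\chi$ takes the value $\pm1$. By (C), $\varphi(1)=c\,\chi(1)$. So $c=1$ and $\varphi=\chi^\circ$.

Now suppose that $\mathbf C$ has an exceptional factor. Then $\mathbf H$ is exceptional and $p$ is good. The root system of $\mathbf C$ is given by a proper subdiagram of an extended Dynkin diagram. If $\mathbf C$ is not a Levi subgroup, the possibilities are $D_4+2A_1$, $D_4+A_3$, $E_7+A_1$ and $E_6+A_2$. Every factor must carry a cuspidal unipotent character, which leaves only ${}^2E_6\times{}^2A_2$ in $E_8$.

If $\mathbf C$ is a Levi subgroup, the Morita equivalence of Bonnafé and Rouquier [BR] takes $\chi$ to a linear twist of a cuspidal unipotent character of the dual Levi subgroup. That subgroup has connected centre, so the unipotent character is inflated from a product of simple adjoint groups. For a simple adjoint group in good characteristic, cuspidal unipotent characters are irreducible modulo every $\ell\ne p$ [DM, Theorem 3.2]. So $\chi^\circ$ is irreducible.

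Consider the remaining case, in $E_8$. Identify the twisted classes of ${}^2E_6$ with the classes of $W(E_6)$. The elliptic ones are those without eigenvalue $-1$, so elliptic functions are unchanged by tensoring with the sign character. We use the following data on $W(E_6)$ [GP].

- The characters with invariants under $W(A_4)$ or $W(D_4)$ are the ten characters $\phi_{1,0}$, $\phi_{6,1}$, $\phi_{20,2}$, $\phi_{30,3}$, $\phi_{15,4}$, $\phi_{15,5}$, $\phi_{64,4}$, $\phi_{60,5}$, $\phi_{81,6}$, $\phi_{24,6}$.
- Removing these and their sign twists leaves the family $\phi_{80,7}$, $\phi_{60,8}$, $\phi_{90,8}$, $\phi_{10,9}$, $\phi_{20,10}$. We abbreviate these five characters by their degrees.
- On the non-elliptic classes $4A_1$, $2A_1$, $A_3+A_1$, the characters $\phi_{80}$, $\phi_{20}$, $\phi_{10}$ have values $(-16,0,0)$, $(4,-4,0)$, $(-6,2,-2)$.

So the elliptic functions killed by $A_4$ and $D_4$ form a space of dimension at most $5-3=2$. Up to sign, the functions of the cuspidal characters ${}^2E_6[1]$ and ${}^2E_6[\theta^{\pm1}]$ are
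$$\tfrac16(\phi_{80}+2\phi_{90}+\phi_{20}+3\phi_{60}+2\phi_{10}),\qquad \tfrac13(\phi_{80}-\phi_{90}+\phi_{20}-\phi_{10}),$$
and they span this space. Let $\chi_1$ and $\chi_2,\chi_2'$ be the corresponding cuspidal characters in $\mathcal E(H,s)$. Then $e_{\chi_2}=e_{\chi_2'}$, and Lemmas 1 and 2 give
$$e_\varphi=c_1e_{\chi_1}+c_2e_{\chi_2}.$$
By (C), $(c_1,c_2)\ne(0,0)$. These pairs, summed over the constituents of $\chi^\circ$, give $(1,0)$ or $(0,1)$. It is therefore enough to show that $c_1$ and $c_2$ are non-negative integers.

The three cuspidal characters lie in a family of eight, with group $S_3$, which is stable under Alvis–Curtis duality. Its wave front set is the class $E_8(a_6)$, whose component group is $S_3$. Let $\Gamma_1,\Gamma_2,\Gamma_3$ be the generalised Gelfand–Graev characters of this class, indexed by the order of an element of $S_3$. They are projective. They are also combinations of Green functions, because all local systems on this class occur in the ordinary Springer correspondence [L3], [T].

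For $\psi$ in the family put $m_i(\psi)=\langle\Gamma_i,\psi\rangle$, and let $n_\psi$ be the denominator of its degree polynomial. Two results apply.

- By Lusztig's formula ([L3, §11], [T]), $m_1(\psi)+3m_2(\psi)+2m_3(\psi)=6/n_\psi$.
- Since $s$ is isolated and the group of the family is the full component group, each of $(1,0,0)$, $(0,1,0)$, $(0,0,1)$ equals $m(\psi)$ for some $\psi$ in the family. This is [Ge, Proposition 6.7] together with [GH, Proposition 2.3]. For its validity in every good characteristic, see the proof of [DM, Proposition 2.2].

The two members with $n_\psi=6$, one of which is $\chi_1$, thus have $m=(1,0,0)$. There are four members with $n_\psi=3$, namely $\chi_2,\chi'_2$ and two others $\psi,\psi'$, and one of the four has $m=(0,0,1)$. The Fourier matrix of $S_3$ shows that $e_\psi+e_{\psi'}-e_{\chi_2}$ is the sum of the functions of the two members with denominator $6$. By (C),
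$$m_3(\chi_2)=m_3(\chi_2')=m_3(\psi)+m_3(\psi').$$
So $m_3(\chi_2)>0$, and hence $m(\chi_2)=(0,0,1)$. Using (C) once more, we find $c_1=\langle\Gamma_1,\varphi\rangle$ and $c_2=\langle\Gamma_3,\varphi\rangle$. These are non-negative integers, as required.

For the last assertion, (A) and Lemma 2 leave only factors of type ${}^3D_4$, $E_6$, ${}^2E_6$ and $E_7$. At a torus that is regular for a root of unity $\zeta$, the multiplicity of a unipotent character is, up to sign, its degree polynomial evaluated at $\zeta$. This gives $\pm1$ for ${}^3D_4[1]$ and ${}^2E_6[1]$ with $\zeta$ of order $6$, and for the other cuspidal characters at the Coxeter torus. $\square$

Let $\tau$ be a supercuspidal irreducible Brauer character in $B_s$, and let $\Phi$ be the character of its projective cover. As $\Phi$ vanishes on $\ell$-singular elements,
$$\langle\Phi,R_{T_x}(\theta_x\eta)\rangle=\langle\Phi,R_{T_x}(\theta_x)\rangle\qquad(1)$$
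for all $\eta$ of $\ell$-power order. These numbers are not all zero, because $\Phi(1)\neq0$. So $\Phi$ has a constituent $\chi\in\mathcal E(H,s)$. It is cuspidal, and Proposition 1 gives $\chi^\circ=\tau$.

For $\ell=2$ we need more information.

**Lemma 3** *If $\ell=2$ and $B_s$ contains a supercuspidal $\tau$, then $\mathbf C$ has no simple factor of classical type or of type ${}^3D_4$.*

**Proof.** All constituents of $\Phi$ in $\mathcal E(H,s)$ reduce to $\tau$. So the right side of (1) is a non-zero multiple of $e_\tau(x)=e_\chi(x)$. If $e_\chi(x)\ne0$ and $t$ is a $2$-element of the torus dual to $T_x$, then $\Phi$ has a constituent in $\mathcal E(H,st)$. That constituent is cuspidal, so the centraliser of $t$ in $\mathbf C$ has a cuspidal unipotent character.

Suppose that $\mathbf C$ has a factor of one of the stated types. In classical type, choose $x$ with $e_\chi(x)\neq0$ so that Frobenius acts on the torus of this factor by a negative scalar, as Lemma 2 allows. In type ${}^3D_4$, use the element $-1$ of $W(D_4)$. The multiplicity there is non-zero because the degrees $\frac12q^3\Phi_1^2\Phi_3^2$ and $\frac12q^3\Phi_1^2\Phi_{12}$ do not vanish at $q=-1$.

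Let $\alpha$ be the highest root of the factor. Then $t=\alpha^\vee(-1)$ is a rational point of the chosen torus, and $p$ is odd. Every root $\beta\neq\pm\alpha$ has $\langle\beta,\alpha^\vee\rangle\in\{0,\pm1\}$. Hence $\{\pm\alpha\}$ is a component of the root system of the centraliser of $t$. A group of type $A_1$ has no cuspidal unipotent character, which is a contradiction. $\square$

We now bring in automorphisms. Let $\mathbf S$ be a pinned simple simply connected group satisfying $(*)$, and put $S=\mathbf S^F$. Let $D$ be the group generated by the standard $p$-power Frobenius and the pinned automorphisms commuting with $F$, taken modulo $F$. It is cyclic unless $\mathbf S$ is split of type $A_n$, $D_n$ or $E_6$. Put $A=\mathbf S_{\rm ad}^F\rtimes D$.

**Proposition 2** *Let $\tau$ be an irreducible supercuspidal $kS$-module, with stabiliser $A_\tau$. There are a lift $(\chi,V)$ of $\tau$ and a finite subgroup $\Lambda\subset A_\tau\times GL(V)$ such that:*

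*(i) $\Lambda$ contains $({\rm Int}\,y,\chi(y))$ for all $y\in S$, and $g\chi(y)g^{-1}=\chi(a(y))$ for all $(a,g)\in\Lambda$;*

*(ii) the projection $\Lambda\to A_\tau$ is surjective, and its kernel has order prime to $\ell$.*

**Proof.** Put $\mathbf H=(\mathbf S\times\mathbf T)/Z(\mathbf S)$, where $\mathbf T$ is the torus of the pinning. In types $G_2$, $F_4$ and $E_8$ take $\mathbf H=\mathbf S$ instead. Then $\mathbf H$ has connected centre, and $B=H\rtimes D$ maps onto $A$ with kernel $Z=Z(\mathbf H)^F$. Let $Q/S$ be a Sylow $\ell$-subgroup of $B_\tau/S$.

The irreducible Brauer characters of $H$ above $\tau$ form one orbit under twisting by the characters of $H/S$ of order prime to $\ell$. Their number is prime to $\ell$, so $Q$ fixes one of them, say $\tilde\tau$. It is supercuspidal. As shown above, $\tilde\tau=\tilde\chi^\circ$ for a cuspidal $\tilde\chi\in\mathcal E(H,s)$, with $s$ of order prime to $\ell$. We proceed in four steps.

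*Step 1. Let $\chi'$ be obtained from $\tilde\chi$ by an element of $B$ and a twist by a character of $H/S$ of order prime to $\ell$. If $\chi'^\circ=\tilde\chi^\circ$, then $\chi'=\tilde\chi$.*

Both characters lie in series of elements of order prime to $\ell$, and in the same block, so they lie in the same series. If the factors of $\mathbf C$ are classical, this series has only one cuspidal character.

Otherwise $\mathbf C$ has exactly one exceptional factor. For connected centre, Jordan decomposition can be chosen compatibly with twists [DiM, Theorem 7.1] and with automorphisms [CS, Theorem 3.1]. So the two cuspidal unipotent characters of that factor differ by a composite of inner, diagonal, graph and field automorphisms. Such automorphisms fix every unipotent character in exceptional type [Ma, Theorem 2.5].

*Step 2. The constituents of $\tilde\chi|_S$ have irreducible and pairwise distinct reductions.*

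We may assume that the type is not $G_2$, $F_4$ or $E_8$. Let $H_1/S$ be the prime-to-$\ell$ part of the abelian group $H/S$, and choose $x$ with $e_{\tilde\tau}(x)=\pm1$. Define $\Psi'$ like $\Psi_x$, but let $\eta$ run over representatives modulo the characters of $H/H_1$. Then $\Psi_x$ is induced from $\Psi'|_{H_1}$. This restriction is an $H$-invariant virtual character that vanishes on $\ell$-singular elements, so it is virtually projective. The constituents of $\tilde\tau|_{H_1}$ are conjugate under $H$, so their number divides
$$\langle\Psi'|_{H_1},\tilde\tau|_{H_1}\rangle=\pm1 .$$
Thus $\tau_1=\tilde\tau|_{H_1}$ is irreducible. As $H/H_1$ is an $\ell$-group, $\tilde\tau$ is the only irreducible Brauer character of $H$ above $\tau_1$.

The restriction $\tilde\chi|_S$ is multiplicity free [L2]. The number $m$ of its constituents is the number of twists fixing $\tilde\chi$. These twists preserve the series of $s$, so they have order prime to $\ell$. By Step 1, they correspond bijectively to the characters of $H_1/S$ that fix $\tau_1$. Hence $\dim{\rm End}_S(\tilde\tau)=m$. But $\tilde\tau|_S$ is semisimple of length at least $m$. So it is a sum of $m$ non-isomorphic simple modules, which proves the claim.

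Let $(\chi,V)$ be the constituent of $\tilde\chi|_S$ that lifts $\tau$. By Step 1, an element of $B_\tau$ sends $\tilde\chi$ to a twist of itself, and by Step 2 it then fixes $\chi$. Step 1 also shows that $Q$ fixes $\tilde\chi$.

*Step 3. The character $\tilde\chi$ extends to $HQ=H\rtimes D_0$, where $D_0\subset D$ is an $\ell$-group.*

This is clear if $D_0$ is cyclic. Otherwise $\mathbf S$ is split, and either $\ell=3$ and the type is $D_4$, or $\ell=2$ and the type is $A_n$, $D_n$ or $E_6$.

In the first case, take a Galois automorphism that inverts the roots of unity of $3$-power order and fixes those of order prime to $3$. It preserves $\mathcal E(H,s)$, so it fixes the unique cuspidal member $\tilde\chi$. It therefore fixes the obstruction to extension, a class in $H^2(D_0,\mu_{3^\infty})$. As it also inverts this class, the class is trivial.

In the second case, Lemma 3 shows that either $\mathbf C$ is a torus, or $s$ is central and the type is $E_6$. If $\mathbf C$ is a torus, $\tilde\chi$ occurs once in the Gelfand–Graev representation. That representation extends to $H\rtimes D_0$, being induced from a $D$-invariant linear character, and so $\tilde\chi$ extends. If $s$ is central, $\tilde\chi$ is the product of a $D_0$-invariant linear character and a unipotent character. The first extends to the semidirect product, and the second extends by [Ma, Theorem 2.4].

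*Step 4. Construction of $\Lambda$.*

The character $\chi$ is fixed by $Q$ and occurs once in $\tilde\chi$, so Step 3 extends it to a representation of $Q$ on $V$. Let $\mu$ be the group of roots of unity of order prime to $\ell$. The group $Z$ acts on $\tilde\chi$ through $\mu$, because $s$ has order prime to $\ell$.

Let $\widehat A$ be the group of pairs $(a,g)\in A_\tau\times GL(V)$ that satisfy the identity in (i). Let $N$ be the normal subgroup generated by $\mu$ and the image of $S$. Then $\widehat A/N$ is a central extension of $A_\tau/{\rm Int}(S)$ by $\overline{\mathbf Q}_\ell^\times/\mu$.

An element of $Q$ that maps into ${\rm Int}(S)$ lies in $SZ$, so its image in $\widehat A$ lies in $N$. The image of $Q$ therefore splits the extension over a Sylow $\ell$-subgroup. Since $\overline{\mathbf Q}_\ell^\times/\mu$ is uniquely divisible by integers prime to $\ell$, the whole extension splits.

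The preimage in $\widehat A$ of a complement is a central extension of $A_\tau$ by $\mu$. Inside it, let $\Lambda$ be generated by the image of $S$ and one element above each element of $A_\tau$. This group is finite and satisfies (i) and (ii). $\square$

**Proof of Theorem 2.** Let $\bar\rho$ be the given representation of $E$. Let $S=\prod S_i$ be the group of points of the simply connected cover of the derived group of $\mathbf H$, decomposed into $\mathbf F_q$-simple factors. The group $E$ acts on $S$, and the image of $S$ in $E$ is normal with solvable quotient. Choose a constituent $\tau=\boxtimes\,\tau_i$ of $\bar\rho|_S$. Each $\tau_i$ is supercuspidal. By Clifford theory $\bar\rho$ is induced from the stabiliser of $\tau$, so we may assume that $E$ fixes $\tau$.

Identify two factors whenever an isomorphism of $\mathbf F_q$-groups carries one $\tau_i$ to the other, and apply Proposition 2 once for each class of factors. The action of $E$ is given by a homomorphism to a product of wreath products $\prod A_{\tau_i}\wr S_{m_i}$. The corresponding product $\prod\Lambda_i\wr S_{m_i}$ maps onto this group and acts on $V=\boxtimes\,V_i$.

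Let $\widehat E$ be the fibre product of $E$ and $\prod\Lambda_i\wr S_{m_i}$. It is a finite extension of $E$ by an abelian group $C$ of order prime to $\ell$. By Proposition 2(i), $S$ maps to $\widehat E$ with normal image $N$, and $\widehat E/N$ is solvable.

The group $\widehat E$ acts on $V$, and the reduction $\bar V$ restricts to $\tau$ on $N$. Hence
$$\bar\rho\cong\bar V\otimes\bar U,\qquad \bar U={\rm Hom}_N(\bar V,\bar\rho),$$
where $\bar U$ is an irreducible representation of $\widehat E/N$. By the theorem of Fong and Swan, every irreducible modular representation of a finite solvable group lifts. Let $U$ be a lift of $\bar U$. Then $V\otimes U$ lifts $\bar\rho$ as a representation of $\widehat E$. The group $C$ has order prime to $\ell$ and acts trivially on the reduction, so it acts trivially on $V\otimes U$. This gives the required representation of $E$. $\square$

**Proof of Theorem 1.** If $G$ is a torus, take the Teichmüller lift. Otherwise we may write
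$$\bar\pi\cong\text{c-Ind}_J^G(\bar\kappa\otimes\bar\rho),$$
with the following properties.

- The subgroup $J$ is open and compact modulo the centre. It has normal compact open subgroups $J^1\subset J^0$, with $J^1$ pro-$p$ and $J/J^0$ abelian.
- The quotient $J^0/J^1=H$ is the group of points of the reductive quotient $\mathbf H$ of a parahoric subgroup, and $J$ acts on $\mathbf H$ by $\mathbf F_q$-automorphisms.
- The representation $\bar\kappa$ is irreducible on $J^1$. The representation $\bar\rho$ is irreducible and trivial on $J^1$.

This is [F1] in case (a) and [KS] in case (b). In case (c) it holds with $\bar\kappa$ trivial, see [HV]. Since $\bar\pi$ is supercuspidal, the constituents of $\bar\rho|_H$ are supercuspidal. This is [F2, Theorem 1] in case (a) and [HV, Theorem 1.3] in cases (b) and (c). Condition $(*)$ holds in all three cases.

The centre of $G$ acts on $\bar\kappa$ and $\bar\rho$ by characters of finite order. So $\bar\rho$ factors through a finite quotient $E$ of $J/J^1$ by a torsion-free subgroup of that centre, and $E$ contains $H$. Theorem 2 gives a lift $\rho$.

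As $J^1$ is pro-$p$, the restriction $\bar\kappa|_{J^1}$ has $p$-power dimension and lifts uniquely to a $\overline{\mathbf Z}_\ell$-lattice. For $j\in J$ there is exactly one automorphism of this lattice that intertwines conjugation by $j$, reduces to $\bar\kappa(j)$, and has as determinant the Teichmüller lift of $\det\bar\kappa(j)$. This is because the principal units of $\overline{\mathbf Z}_\ell$ are uniquely $p$-divisible. By uniqueness, these automorphisms form a representation $\kappa$ of $J$ with finite image.

Let $L$ be a stable lattice in a model of $\kappa\otimes\rho$ over a finite extension of $\mathbf Q_\ell$. Then $\text{c-Ind}_J^GL$ is a lattice in $\pi=\text{c-Ind}_J^G(\kappa\otimes\rho)$, with reduction $\bar\pi$. Its invariants under an open pro-$p$ subgroup form a free module whose reduction is the space of invariants in $\bar\pi$. Hence $\pi$ is admissible. A proper non-zero subrepresentation of $\pi$ would give one of $\bar\pi$, so $\pi$ is irreducible. It is supercuspidal because it is compactly induced, and its central character has finite order. This proves Theorem 1. $\square$

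## 3 Acknowledgements

The question comes from the use of lifts in the work of Khare and Vignéras on $GL_n$. The idea of looking for lifts among cuspidal characters with irreducible reduction is due to Geck and Hiss. The projectivity behind Lemma 1 is the theorem of Eteve and of Zhu, which builds on the free-monodromic tilting sheaves of Bezrukavnikov and Yun [BY]. The arguments in Step 3 of Proposition 2 follow Isaacs's use of $\ell$-rational characters for solvable groups and Späth's use of Gelfand–Graev representations to extend characters.
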